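\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{example}[proposition]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Ruelle-Pollicott resonances in unbounded negative curvature and for the Weil-Petersson flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a geodesic flow has a discrete Ruelle-Pollicott spectrum in the whole complex plane when the curvature tends to $-\infty$ in the ends. The metric may be incomplete. We assume scale invariant derivative bounds and a convexity condition, but no model for the ends. For the Weil-Petersson flow on the moduli spaces of complex dimension one, the resonances are the zeros of an entire dynamical determinant.
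\end{abstract}

Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $M$ of a negatively curved manifold $N$. Denote by $X$ its generator and by $\mu$ the Liouville measure. The Laplace transforms of its correlation functions are the matrix coefficients of the resolvent
\[
R(s)f=\int_0^\infty e^{-st}f\circ\varphi_{-t}\,dt,\qquad \Re s>0,
\]
which is bounded on $L^2(M,\mu)$. If a geodesic is incomplete, the integral runs over its time of existence. When $R(s)$ continues meromorphically, its poles are the resonances of Pollicott and Ruelle \cite{Po,Ru}. For compact $N$ it continues to all of $\C$ \cite{BL,FS}, and the resonances are the zeros of a determinant built from the closed orbits \cite{GLP,DZ}. This remains true when only the trapped set is compact \cite{DG}.

Guedes Bonthonneau and Weich \cite{GBW} obtained a continuation to $\C$ with a noncompact trapped set, for manifolds whose ends are hyperbolic cusps. Their proof inverts the flow explicitly on the zeroth Fourier mode of each cusp, so it relies on the exact symmetry of the ends. They conjecture that the conclusion fails for ends that merely have pinched curvature.

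The purpose of this article is to show that symmetry becomes irrelevant once the curvature tends to $-\infty$. We work with \emph{steep} manifolds, defined in Section~\ref{sec:steep}. Their curvature is at most $-\kappa^2$, for a function $\kappa$ tending to infinity. Their geometry is bounded at the scale $1/\kappa$, and their ends carry an almost convex function. They may have any dimension, be complete or not, and have finite or infinite volume.

\begin{theorem}\label{thm:res}
On a steep manifold, $R(s):C_c^\infty(M)\to\mathcal D'(M)$ extends meromorphically from $\Re s>0$ to $\C$. The polar part at each pole has finite rank.
\end{theorem}

The \emph{multiplicity} of a resonance is the rank of the residue. Our second result relates the resonances to closed geodesics. For a closed orbit $\gamma$, not necessarily primitive, let $T_\gamma$ be its period and $\mathcal P_\gamma$ its linearized Poincar\'e map. Let $\gamma^\sharp$ be the underlying primitive orbit and $T^\sharp_\gamma$ its period.

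\begin{theorem}\label{thm:det}
Let $N$ be steep with sharp ends (Definition~\ref{def:sharp}). Then
\[
d(s)=\exp\Big(-\sum_\gamma\frac{T_\gamma^\sharp}{T_\gamma}\,\frac{e^{-sT_\gamma}}{|\det(1-\mathcal P_\gamma)|}\Big)
\]
converges for $\Re s>0$ and extends to an entire function. Its zeros are exactly the resonances, with their multiplicities.
\end{theorem}

The main example is the Weil-Petersson metric, which is incomplete and has unbounded curvature.

\begin{corollary}\label{cor:WP}
Theorems~\ref{thm:res} and~\ref{thm:det} hold for the Weil-Petersson geodesic flow on $\mathcal M_{1,1}$ and on $\mathcal M_{0,4}$. Moreover, for $\delta>0$ and for $f\in C_c^\infty(M)$ or $f=1$,
\begin{equation}\label{eq:sumrule}
\lim_{T\to\infty}\ \frac1\delta\sum_{T<T_\gamma\le T+\delta}\frac{\int_{\gamma^\sharp}f\,dt}{|\det(1-\mathcal P_\gamma)|}=\frac1{\mu(M)}\int_Mf\,d\mu .
\end{equation}
\end{corollary}

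For complete surfaces of finite type the convexity condition is automatic.

\begin{corollary}\label{cor:surf}
Let $N$ be a complete surface with finitely generated fundamental group and curvature $K<0$. Suppose that $K\to-\infty$ at infinity and that $|\nabla^jK|\le C_j|K|^{1+j/2}$ for all $j$. Then the conclusion of Theorem~\ref{thm:res} holds.
\end{corollary}

Let us place these statements among earlier results.

Corollary~\ref{cor:surf} is a classical counterpart of a theorem of Donnelly and Li \cite{DL}, by which the Laplacian on such a surface has discrete spectrum. It stands to their theorem as \cite{GBW} stands to the continuation of the resolvent of the Laplacian on cusp manifolds.

The Weil-Petersson flow is ergodic by work of Burns, Masur and Wilkinson \cite{BMW}. Together with Matheus, they proved by symbolic dynamics that it mixes exponentially on $\mathcal M_{1,1}$ and $\mathcal M_{0,4}$ \cite{BMMW2}. This continues $R(s)$ to a thin strip, and we know of no earlier result beyond such a strip. They also raise the question of adapting anisotropic spaces to this flow. For the Teichm\"uller flow, a partial continuation is due to Avila and Gou\"ezel \cite{AG}.

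The weights in Theorem~\ref{thm:det} cannot be dropped. The number of closed Weil-Petersson geodesics grows faster than any exponential \cite{BMM}, so the unweighted Ruelle product converges nowhere. Formula \eqref{eq:sumrule} is the sum rule of Hannay and Ozorio de Almeida \cite{HO}; see \cite{Pa} for compact hyperbolic flows. Hamenst\"adt \cite{Ha} showed that ergodic measures of the Weil-Petersson flow are limits of measures on closed orbits.

Our results have two limitations. First, they give no estimates as $|\operatorname{Im}s|\to\infty$, and hence no new mixing rate. Second, they do not apply to moduli spaces of higher dimension, where some curvatures tend to zero and mixing is not rapid \cite{BMMW1}.

We now outline the proof. We slow the flow down by the factor $\kappa$. The observation that such a time change yields a uniformly hyperbolic flow is due to \cite{BMMW2}, for singular surfaces. After the time change the spectral parameter appears as the potential $s/\kappa$, which vanishes at infinity. An escape function and an absorbing potential then give an inverse modulo smoothing operators, as in \cite{FS,DZ}. It was remarked in \cite{GBW} that this step should only need bounded geometry on a cover. The difficulty, as there, is that smoothing operators are not compact. Instead of solving a model problem in the ends, we correct the parametrix by the $L^2$ resolvent at one point of the right half-plane. Convexity shows that this resolvent gains a power of $\kappa$ after averaging over directions. It follows that the absorbing potential is a relatively compact perturbation, and compactness at one point gives the continuation to every disc.

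Section~\ref{sec:geom} contains the definitions and the hyperbolicity of the slowed flow. The first parametrix is built in Section~\ref{sec:param}. Theorem~\ref{thm:res} is proved in Section~\ref{sec:cont} and Theorem~\ref{thm:det} in Section~\ref{sec:det}. The corollaries are deduced in Section~\ref{sec:ex}. Appendix~\ref{app} collects the facts on quantization that we use.

\section{Geometric preliminaries}\label{sec:geom}

\subsection{Steep manifolds}\label{sec:steep}

Let $(\tilde N,g)$ be a smooth connected Riemannian manifold of dimension $n\ge2$, possibly incomplete. Let $\Gamma$ be a group of isometries acting properly discontinuously on $\tilde N$ and freely on $S\tilde N$. We set $N=\Gamma\backslash\tilde N$ and $M=\Gamma\backslash S\tilde N$. Thus $M$ is a manifold, while $N$ may be an orbifold. We identify objects on the quotient with $\Gamma$-invariant objects on the cover.

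\begin{definition}\label{def:steep}
We call $N$ \emph{steep} if there are a smooth function $\kappa:N\to(0,\infty)$ with compact sublevel sets and a $C^2$ function $\rho:N\to\R$ such that the following hold.
\begin{enumerate}[(A)]
\item The sectional curvatures at each point $x$ are at most $-\kappa(x)^2$.
\item On $\tilde N$, the metric $\hat g=\kappa^2g$ is complete and has positive injectivity radius. Its curvature tensor and the form $d\log\kappa$ are bounded for $\hat g$, together with all their covariant derivatives.
\item For some $c,C>0$ we have, with respect to $g$,
\[
|d\rho|\le C,\qquad \Hess\rho\ge-Cg,\qquad \tr\Hess\rho\ge c\kappa-C .
\]
\end{enumerate}
\end{definition}

Note that $\inf\kappa>0$, and that no lower bound is imposed on the injectivity radius of the quotient.

\begin{definition}\label{def:sharp}
A steep manifold has \emph{sharp ends} if some compact set meets every closed geodesic, and if $N$ is covered by unit balls for $\hat g$ whose centres $x_i$ satisfy $\sum_i\kappa(x_i)^{-1/2}<\infty$.
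\end{definition}

\begin{example}
Take a finite volume hyperbolic manifold with toral cusps. Keeping the curvature negative, deform each cusp to $dr^2+f(r)^2d\theta^2$, and let $a>1$. The choice $f=e^{-r^a}$ as $r\to\infty$ is complete and steep, with $\kappa\asymp r^{a-1}$ and $\rho=-r$. The choice $f=r^a$ as $r\to0$ is incomplete and steep with sharp ends, with $\kappa\asymp1/r$ and $\rho=r$.
\end{example}

\subsection{The slowed flow}

From now on $N$ is steep. Write tangent vectors to $M$ as pairs $(J,J')$ of horizontal and vertical components, and give $M$ the metric $\kappa^2|J|^2+|J'|^2$. Put
\[
Y=\kappa^{-1}X .
\]
By (B), in a normal chart of $\hat g$ centred at $x_0$, the metric $\kappa(x_0)^2g$ and the function $\log(\kappa/\kappa(x_0))$ are bounded in $C^\infty$, uniformly in $x_0$. Hence $S\tilde N$ has bounded geometry, and $Y$ is bounded with all its derivatives. The same holds for the differential of the logarithm of the density of $\mu$. All estimates on derivatives below refer to the corresponding uniform charts.

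The flow $\psi_\tau$ of $Y$ is complete, and $dt=\kappa^{-1}d\tau$ along orbits. Let $\Psi_\tau$ be its symplectic lift to $T^*M$ and $H$ the generator of this lift. The function $p(\xi)=\xi(Y)$ is conserved by $\Psi_\tau$.

\begin{lemma}\label{lem:hyp}
There is $T>0$ such that $\max(|\Psi_T\xi|,|\Psi_{-T}\xi|)\ge5|\xi|$ whenever $p(\xi)=0$.
\end{lemma}

\begin{proof}
Such a covector is the Wronskian $(J,J')\mapsto\langle j,J'\rangle-\langle j',J\rangle$ with a normal Jacobi field $j$. It therefore evolves by the Jacobi equation, and $|\xi|^2=|j|^2+\kappa^{-2}|j'|^2$. By (A), the quantity $I=\langle j,j'\rangle$ satisfies
\begin{equation}\label{eq:I}
\frac{dI}{dt}\ge|j'|^2+\kappa^2|j|^2,\qquad\text{that is,}\qquad\frac{dI}{d\tau}\ge\kappa|\xi|^2 .
\end{equation}
Reversing time if necessary, assume that $I\ge0$ at $\tau=0$. The quantity $\kappa|\xi|^2$ changes by a bounded factor when $\tau$ changes by at most $1$. So $I\ge c\kappa|\xi|^2$ for $\tau\ge1$. Since $I\le\kappa|j||\xi|$, we obtain for $\tau\ge1$
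\[
|j|\ge c|\xi|,\qquad\frac{d|j|^2}{d\tau}=\frac{2I}\kappa\ge2c|j|^2 .
\]
Thus $|\xi|$ grows exponentially in $\tau$, with uniform constants.
\end{proof}

Define the function, homogeneous of degree one,
\[
E(\xi)=\int_0^T\big(|\Psi_\tau\xi|-|\Psi_{-\tau}\xi|\big)\,d\tau .
\]
Then $HE=|\Psi_T\xi|+|\Psi_{-T}\xi|-2|\xi|\ge3|\xi|$ on $\{p=0\}$. By uniformity there are $\varepsilon_0>0$ and $C_0\ge2$ such that
\begin{equation}\label{eq:E}
HE\ge2|\xi|\ \text{ on }\ \cC:=\{|p|\le\varepsilon_0|\xi|\},\qquad|E|\le C_0|\xi|,\qquad\big|H|\xi|\big|\le C_0|\xi| .
\end{equation}
The smaller cone $\cC'=\{|p|\le\varepsilon_0e^{-2C_0}|\xi|\}$ satisfies $\Psi_\tau\cC'\subset\cC$ for $|\tau|\le2$.

\section{Anisotropic spaces and a first parametrix}\label{sec:param}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{A family of escape functions}

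Theorem~\ref{thm:res} only needs the function $G_0$ below. The functions $G_k$ drop steeply at frequency $2^k$, and will be used to estimate traces.

\begin{lemma}\label{lem:esc}
There is $r_0>0$ such that for every $m\ge1$ there are smooth real functions $G_k$ on $T^*M$, $k\ge0$, with the following properties. The constants $C$ do not depend on $k$.
\begin{enumerate}[(i)]
\item $|\partial_z^\alpha\partial_\xi^{\alpha'}G_k|\le C_{\alpha\alpha'}\log(2+|\xi|)\langle\xi\rangle^{-|\alpha'|}$. For each $k$, the difference $G_k-G_0$ is bounded.
\item $HG_k\le-m$ on $\cC\cap\{|\xi|\ge2r_0\}$.
\item For $\xi\in\cC'$ and $1\le\tau\le2$, we have $e^{G_k(\xi)-G_k(\Psi_{-\tau}\xi)}\le C$. If in addition $2^{k-1}\le|\xi|\le2^{k+1}$, the bound improves to $C2^{-(4n+1)k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=E/|\xi|$, $\varepsilon=1/(2C_0)$ and $r_0=2/\varepsilon$. By \eqref{eq:E},
\begin{equation}\label{eq:beta}
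H\beta\ge1\quad\text{on }\cC\cap\{|\beta|\le2\varepsilon\}.
\end{equation}
Choose smooth odd nondecreasing functions $\chi_1,\chi_2$. We require $\chi_1=0$ on $[0,\varepsilon/2]$ and $\chi_1=1$ on $[\varepsilon,\infty)$. We require $\chi_2'=1$ on $[0,\varepsilon]$ and $\chi_2'=0$ on $[2\varepsilon,\infty)$. Set
\[
F=\tfrac{C_0}2\big(\chi_1(\beta)\log|E|+\chi_2(\beta)\big),
\]
so that
\[
\tfrac2{C_0}HF=\chi_1'(\beta)(H\beta)\log|E|+\chi_1(\beta)\frac{HE}E+\chi_2'(\beta)H\beta .
\]
On $\cC\cap\{|\xi|\ge r_0\}$ all three terms are nonnegative. The second is at least $2/C_0$ where $|\beta|\ge\varepsilon$, and the third is at least $1$ elsewhere. Hence $HF\ge1$ on this set.

Next let $C_1=2C_0e^{2C_0}$ and $\eta=1/(2C_0C_1)$. Choose a smooth odd nondecreasing $\chi_3$ which is the identity on $[0,C_1]$ and is constant on $[2C_1,\infty)$. Set
\[
\theta_k=\chi_3(E/\omega_k),\qquad\omega_k=2^k+\eta|\xi| .
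\]
On $\cC\cap\{|E|\le2C_1\omega_k\}$, \eqref{eq:E} gives
\[
H(E/\omega_k)\ge(2-2C_1C_0\eta)|\xi|/\omega_k=|\xi|/\omega_k .
\]
Thus $H\theta_k\ge0$ on $\cC$. Suppose that $\xi\in\cC'$ and $2^{k-1}\le|\xi|\le2^{k+1}$. For $|\tau|\le2$ the orbit of $\xi$ stays in $\cC$, and on it $|E|\le C_1\omega_k$ and $|\xi|\ge c\,\omega_k$. Therefore
\begin{equation}\label{eq:theta}
\theta_k(\xi)-\theta_k(\Psi_{-\tau}\xi)\ge c\qquad(1\le\tau\le2).
\end{equation}

With $\ell=(4n+1)(\log2)/c$, define
\[
G_k=-\big(1-\chi(|\xi|/r_0)\big)\,(mF+\ell k\theta_k).
\]
For $|\xi|\ge1$, the function $\theta_k$ satisfies the estimates of a symbol of order $0$ with the additional factor $\min(1,2^{-k}|\xi|)$. Since $k\min(1,2^{-k}|\xi|)\le C\log(2+|\xi|)$, we get (i). Property (ii) follows from $HF\ge1$ and $H\theta_k\ge0$. Property (iii) follows from (i) for bounded $\xi$, and from these two inequalities and \eqref{eq:theta} for large $\xi$.
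\end{proof}

Let $\Op$ be the semiclassical quantization of Appendix~\ref{app}, and put $A_k=\Op(e^{G_k})$. By (i), $A_k$ has a parametrix $B_k$ with symbol in $e^{-G_k}S^0$, and both operators are bounded in $\Psi^r$ uniformly in $k$, for some integer $r\ge n$.

\begin{definition}
For small $h$, let $\cH_k$ be the completion of $C_c^\infty(M)$ for the norm $\|A_ku\|_{L^2}$. We write $\cH=\cH_0$. For $a\in\R$, the space $\kappa^a\cH_k$ has the norm $\|\kappa^{-a}u\|_{\cH_k}$.
\end{definition}

Since $A_kB_k$ and $B_kA_k$ equal $1$ modulo $h^\infty\Psi^{-\infty}$, we have $H^r\subset\cH_k\subset H^{-r}$ uniformly in $k$. For the same reason $A_k:\cH_k\to L^2$ is unitary, with inverse $B_k(A_kB_k)^{-1}$. So the norm and the trace norm of an operator $V$ on $\cH_k$ are comparable to those of $A_kVB_k$ on $L^2$. In particular $\Psi^0$ acts on $\cH_k$ with bounds uniform in $k$, and $\kappa^a\cH_k\subset\kappa^{a'}\cH_k$ for $a\le a'$. All the $\cH_k$ coincide as topological vector spaces, although their norms are not uniformly equivalent.

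\subsection{Inversion with an absorbing potential}

Fix $b>1$; we shall work in the disc $|s|\le b$. We introduce an auxiliary parameter $\lambda$ and set
\[
P=P(s,\lambda)=Y+s\kappa^{-1}+\lambda,\qquad L_\tau=e^{-\tau P}.
\]
Thus $P(s,0)=\kappa^{-1}(X+s)$. The operator $L_\tau$ is the pull-back by $\psi_{-\tau}$ followed by a multiplication. On each space $\kappa^aH^j$ it satisfies
\begin{equation}\label{eq:growth}
\|L_\tau\|\le Ce^{(C-\Re\lambda)\tau},\qquad\tau\ge0,
\end{equation}
where $C$ depends on $a,j,b$.

\begin{proposition}\label{prop:param}
For every large $m$ one can choose $h>0$ and $Q\in\Psi^{-\infty}$ such that the following holds. For $|s|\le b$, $\lambda\ge0$, $|a|\le1$ and $k\ge0$, the closure of $P+Q$ on $\kappa^a\cH_k$ is invertible. Its inverse $S=S(s,\lambda)$ is bounded uniformly in all these parameters, and does not depend on $a$ or $k$.
\end{proposition}

\begin{proof}
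Take $Q=\Op(q)$ with $q=M_0\,\chi(|\xi|/2r_0)$, where $M_0$ is to be chosen. Let $u\in C_c^\infty(M)$ and $v=A_k\kappa^{-a}u$. The operator $Y_0=Y+\frac12\operatorname{div}_\mu Y$ is antisymmetric. The symbol calculus gives
\begin{equation}\label{eq:conj}
A_k\kappa^{-a}(P+Q)u=(Y_0+\Op(w)+\lambda)v+O_{L^2}(h\|v\|),
\end{equation}
where
\[
w=-HG_k+q+s\kappa^{-1}+aY\log\kappa-\tfrac12\operatorname{div}_\mu Y .
\]
The remainder does not involve $\lambda$.

To use the ellipticity of $Y$ outside $\cC$, let $U\in\Psi^{-3/4}$ be the symmetric part of $\Op(p\langle\xi\rangle^{-7/4})$. The principal symbol of $hY_0$ is $ip$, the operator $U\Op(w)$ is bounded, and $\Re\langle\lambda v,iUv\rangle=0$. Hence, for any fixed $M_1>0$,
\begin{equation}\label{eq:pair}
\Re\big\langle(Y_0+\Op(w)+\lambda)v,(1+ihM_1U)v\big\rangle\ge\Re\langle\Op(\sigma)v,v\rangle-Ch\|v\|^2,
\end{equation}
with $\sigma=\Re w+M_1p^2\langle\xi\rangle^{-7/4}$.

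We now arrange that $\sigma\ge2$ everywhere. On $\cC\cap\{|\xi|\ge2r_0\}$, Lemma~\ref{lem:esc}(ii) gives $\sigma\ge m-C(1+b)$ with $C$ independent of $m$, so we take $m$ large. On $\{|\xi|\le2r_0\}$ we then take $M_0$ large. On the remaining set $\sigma\ge cM_1\langle\xi\rangle^{1/4}-C\log(2+|\xi|)$, so we finally take $M_1$ large.

The symbol $\sigma$ has order $1/4$ and type $(1,0)$. By the chain rule, $\sqrt{\sigma-1}$ lies in the class $S^{1/8}$ of Appendix~\ref{app}. Therefore
\[
\Op(\sigma-1)=\Op(\sqrt{\sigma-1})^*\Op(\sqrt{\sigma-1})+O_{L^2\to L^2}(h).
\]
With \eqref{eq:conj} and \eqref{eq:pair}, this gives for small $h$
\begin{equation}\label{eq:apriori}
\|u\|_{\kappa^a\cH_k}\le2\|(P+Q)u\|_{\kappa^a\cH_k}.
\end{equation}

The domain of the closure is the completion of $C_c^\infty(M)$ in the graph norm of $Y$. It is independent of $(s,\lambda)$ and contains $\kappa^aH^{r+1}$. By \eqref{eq:apriori}, the closure is injective with closed range. For large $\lambda$, \eqref{eq:growth} and a Neumann series solve $(P+Q)u=f$ in $\kappa^aH^{r+1}$ for every $f$ in that space. So the range is dense and the closure is invertible. The method of continuity extends this to all $\lambda\ge0$. The inverses agree for different $a$ because the domains are nested.
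\end{proof}

From now on $m$, $h$ and $Q$ are fixed. By Neumann series, $S(s,\lambda)$ is holomorphic, with the same uniformity, for $|s|<b$ and $\lambda$ in a complex neighbourhood of $[0,\infty)$. We put
\[
R_Q=S\kappa^{-1}.
\]
For $\lambda=0$ this is the inverse of $X+\kappa Q+s$, and it satisfies
\begin{equation}\label{eq:RQ}
R_Q(s)-R_Q(s')=(s'-s)R_Q(s)R_Q(s').
\end{equation}

\section{Continuation of the resolvent}\label{sec:cont}

\subsection{A gain of weight on the right half-plane}

For $\Re s>0$ and $\Re\lambda\ge0$, define
\[
R(s,\lambda)f=\int_0^\infty L_\tau(\kappa^{-1}f)\,d\tau .
\]
Changing variables from $\tau$ to $t$ shows that $R(s,0)=R(s)$ and that $|R(s,\lambda)f|\le R(\Re s)|f|$. Thus $R(s,\lambda)$ is bounded on $L^2$, holomorphic for $\Re\lambda>0$, and strongly continuous up to $\lambda=0$. The next lemma is a classical analogue of Kato's smoothing estimates \cite{Ka}. It is the only place where (C) is used.

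\begin{lemma}\label{lem:kato}
The operator $R(s,\lambda)$ is bounded from $\kappa^{1/4}H^r$ to $\kappa^{-1/4}H^{-r}$, uniformly in $\Re\lambda\ge0$ and locally uniformly in $\Re s>0$.
\end{lemma}

\begin{proof}
With $C$ as in (C), define $W\ge1$ on $M$ by
\[
W(x,v)^2=\Hess\rho(v,v)+C+1=X\big(d\rho(v)\big)+C+1 .
\]
Since $d\rho$ is bounded, the integral of $W^2\,dt$ over any geodesic segment of length at most $1$ is bounded. Put $\sigma=\Re s$. Then $\int_0^\infty e^{-\sigma t}W^2\circ\varphi_{\pm t}\,dt\le C_\sigma$, where we integrate over the time of existence. By the Cauchy-Schwarz inequality and the invariance of $\mu$,
\begin{align*}
|\langle R(s,\lambda)Wf,Wf'\rangle|^2
&\le\iint e^{-\sigma t}(W^2\circ\varphi_{-t})|f'|^2\,dt\,d\mu\\
&\qquad\times\iint e^{-\sigma t}W^2|f\circ\varphi_{-t}|^2\,dt\,d\mu\\
&\le C_\sigma^2\|f\|^2\|f'\|^2 .
\end{align*}
It remains to show that $\|W^{-1}\kappa^{1/4}f\|_{L^2}\le C\|f\|_{H^r}$.

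Let $\nu$ be the largest eigenvalue of the nonnegative form $\Hess\rho+Cg$ at $x$, and $e$ a corresponding unit eigenvector. By (C), $1+\nu\ge c'\kappa(x)$. Hence
\[
\int_{S_x}W^{-2}dv\le\int_{S_x}\frac{dv}{1+\nu\langle v,e\rangle^2}\le C(1+\nu)^{-1/2}\le C\kappa(x)^{-1/2}.
\]
So $\|W^{-1}\kappa^{1/4}f\|^2\le C\int_N\sup_{S_x}|f|^2\,dx$. The Sobolev embedding on the fibres completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

We first show that $R(s)$ acts on the anisotropic spaces. This is not obvious even for large $\Re s$, because the damping $s/\kappa$ vanishes at infinity. The parameter $\lambda$ was introduced for this purpose.

\begin{lemma}\label{lem:ident}
Let $\Re s>0$, $|s|<b$ and $\lambda\ge0$. On $\cH\cap L^2$, the operator $R=R(s,\lambda)$ satisfies
\begin{equation}\label{eq:main}
R=R_Q+(R_Q+SQR)\,\kappa QR_Q .
\end{equation}
The right hand side is bounded from $\kappa^{1/4}\cH_k$ to $\kappa^{-1/4}\cH_k$, uniformly in $k$ and $\lambda$. Its second term is compact on $\cH$.
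\end{lemma}

\begin{proof}
By Proposition~\ref{prop:param}, $R_Q$ maps $\kappa^a\cH_k$ to $\kappa^{a-1}\cH_k$ for $0\le a\le1$. Since $Q$ is smoothing,
\begin{equation}\label{eq:smooth}
\kappa QR_Q:\kappa^a\cH_k\to\kappa^aH^{r+1}
\end{equation}
is uniformly bounded. We claim that for $f\in\cH\cap L^2$ and $f'\in H^{r+1}$,
\begin{equation}\label{eq:two}
Rf=R_Qf+R\kappa QR_Qf,\qquad Rf'=R_Qf'+SQRf' .
\end{equation}

Suppose first that $\lambda$ is large. Then $PR=\kappa^{-1}$, and by \eqref{eq:growth} the operator $P$ is injective on $H^{-r}$. Both sides of the first identity lie in $H^{-r}$ and are mapped by $P$ to $\kappa^{-1}f$, so they are equal. Again by \eqref{eq:growth}, $Rf'$ lies in $H^{r+1}$, hence in the domain of $P+Q$. Applying $S$ to $(P+Q)Rf'=\kappa^{-1}f'+QRf'$ gives the second identity.

All terms in \eqref{eq:two} are distributions which depend holomorphically on $\lambda$ near $(0,\infty)$ and continuously on $\lambda\ge0$. So \eqref{eq:two} holds for every $\lambda\ge0$. Taking $f'=\kappa QR_Qf$ gives \eqref{eq:main}.

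By Lemma~\ref{lem:kato} and Proposition~\ref{prop:param}, the operator $R_Q+SQR$ is uniformly bounded from $\kappa^{1/4}H^r$ to $\kappa^{-1/4}\cH_k$. Together with \eqref{eq:smooth} for $a=1/4$, this proves the bound. By \eqref{eq:smooth} for $a=0$, the second term of \eqref{eq:main}, acting on $\cH$, factors through the inclusion $H^{r+1}\to\kappa^{1/4}H^r$. This inclusion is compact by Rellich's theorem, since $\kappa\to\infty$.
\end{proof}

We keep the notation $R$ for the extension given by \eqref{eq:main}. The next statement implies Theorem~\ref{thm:res}, since $b$ is arbitrary.

\begin{proposition}\label{prop:cont}
The family $R(s):\cH\to\cH$ extends meromorphically to $|s|<b$. At each pole the residue is a projector of finite rank, and the other polar coefficients are nilpotent of finite rank. Away from the poles, $R(s)$ is bounded from $\kappa^{1/4}\cH_k$ to $\kappa^{-1/4}\cH_k$, uniformly in $k$ and locally uniformly in $s$.
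\end{proposition}

\begin{proof}
By \eqref{eq:RQ}, the operator $1+(s-1)R_Q(1)$ has the inverse $1-(s-1)R_Q(s)$ for all $|s|<b$. By Lemma~\ref{lem:ident}, $R(1)-R_Q(1)$ is compact. So $1+(s-1)R(1)$ is a holomorphic family of Fredholm operators on this disc, and it is invertible at $s=1$. By analytic Fredholm theory,
\[
R(1)\big(1+(s-1)R(1)\big)^{-1}
\]
is meromorphic there, with polar parts of finite rank.

The operator $R(1)$ preserves $\cH\cap L^2$. For $f$ in this space and $s$ near $1$, the series $\sum_j(1-s)^jR(1)^{j+1}f$ converges both in $\cH$ and in $L^2$. Its sum in $L^2$ is $R(s)f$, so the family above does continue $R(s)$. It satisfies the resolvent identity, which implies the statement on the polar coefficients.

The resolvent identity also gives
\[
R(s)=R(1)+(1-s)R(1)^2+(1-s)^2R(1)R(s)R(1).
\]
Hence $R(s)$ is meromorphic from $\kappa^{1/4}\cH$ to $\kappa^{-1/4}\cH$, and \eqref{eq:main} with $\lambda=0$ persists on the whole disc. On its right hand side $R$ only enters as an operator from $\kappa^{1/4}H^r$ to $\kappa^{-1/4}H^{-r}$. This gives the uniformity in $k$.
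\end{proof}

\subsection{Resonances on the imaginary axis}

\begin{proposition}\label{prop:axis}
Assume that $\mu(M)<\infty$ and that almost every geodesic is complete. Then the only pole with $\Re s\ge0$ is a simple pole at $0$, and its residue is the orthogonal projector onto the constants.
\end{proposition}

\begin{proof}
The flow is now a unitary group. By the spectral theorem, a pole at $i\omega$ is simple, and its residue is the orthogonal projector onto $\mathcal E=\ker_{L^2}(X+i\omega)$. By Proposition~\ref{prop:cont}, $\mathcal E$ is finite dimensional and is contained in $\cH$ for every large $m$. By the definition of $G_0$, the wavefront set of any $u\in\mathcal E$ therefore avoids $\{\beta<-\varepsilon\}$.

The flip $\iota(x,v)=(x,-v)$ changes the sign of $\beta$, and $u\mapsto\bar u\circ\iota$ preserves $\mathcal E$. So $\WF(u)\subset\{p=0,\ |\beta|\le\varepsilon\}$. As $\WF(u)$ is invariant under $\Psi_\tau$, it is empty by \eqref{eq:beta}.

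Thus $u$ is smooth. Represent the restriction of $du$ to the contact hyperplane by a complex pair $(j,j')$, as in Lemma~\ref{lem:hyp}. Along an orbit this pair solves the Jacobi equation up to the factor $e^{-i\omega t}$. Hence the smooth function $I=\Re\langle j,\bar{j'}\rangle$ on $M$ satisfies $XI\ge|j'|^2+\kappa^2|j|^2$, as in \eqref{eq:I}. Poincar\'e recurrence forces $j=j'=0$. The contact hyperplanes are bracket generating, so $u$ is constant and $\omega=0$.
\end{proof}

\section{The dynamical determinant}\label{sec:det}

In this section $N$ has sharp ends. For $f\in C_c^\infty(M)$ or $f=1$ we study
\[
Z_f(s)=\sum_\gamma\frac{e^{-sT_\gamma}\int_{\gamma^\sharp}f\,dt}{|\det(1-\mathcal P_\gamma)|}.
\]
Let $\tau_\gamma$ be the period of $\gamma$ for the flow $\psi_\tau$. Closed orbits are nondegenerate by Lemma~\ref{lem:hyp}, and they all meet a compact set. So only finitely many have $\tau_\gamma$ below a given bound, and $\inf T_\gamma>0$.

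We fix a partition of unity $1=\sum_if_i$ on $N$ as follows. Take a Borel partition subordinate to the balls of Definition~\ref{def:sharp}, and smooth the indicator functions by a mollifier at unit scale for $\hat g$ on the cover. Then $f_i\ge0$ is supported within bounded distance of $x_i$. The $f_i$ and their partial sums are uniformly bounded with all derivatives.

\subsection{Trace estimates}

We cut traces into dyadic pieces, in the spirit of Baladi and Tsujii \cite{BT}. Each piece is small because the flow moves it across the level sets of $E$. Define $D_k$ by
\[
D_0+\dots+D_k=\Op\big(\chi(2^{-k}|\xi|)\big).
\]
Fix $\varpi\in C_c^\infty((1,2))$ with $\varpi\ge0$ and $\int\varpi=1$, and put
\[
\Lambda=\Lambda(s,\lambda)=\int\varpi(\tau)L_\tau\,d\tau .
\]

\begin{lemma}\label{lem:trace}
For $|s|\le b$ and $\lambda$ within distance $1$ of $[0,\infty)$,
\[
\|\Lambda\|_{\cH_k\to\cH_k}\le Ce^{-\Re\lambda/2},\qquad
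\|\kappa^{-1/4}f_iD_k\Lambda\kappa^{-1/4}\|_{\tr,\cH_k}\le C\,2^{-k}\kappa(x_i)^{-1/2}.
\]
If $f_i$ is replaced by a fixed $f\in C_c^\infty(M)$, the trace norm is at most $C_f2^{-k}$, with or without the weights.
\end{lemma}

\begin{proof}
Choose a symbol $c$ of order $0$ and type $(1,0)$, supported in $\cC'\cup\{|\xi|\le2\}$, such that $p$ is elliptic on the support of $1-c$. Split $\Lambda=\Op(1-c)\Lambda+\Op(c)\Lambda$.

By ellipticity, for every $j$ we have $\Op(1-c)\in\Psi^{-j}P(s,0)^j+\Psi^{-\infty}$. Integration by parts gives
\[
P(s,0)^j\Lambda=\int\partial_\tau^j\big(\varpi(\tau)e^{-\lambda\tau}\big)\,e^{-\tau P(s,0)}\,d\tau .
\]
So $\Op(1-c)\Lambda=\int_1^2V_\tau\psi_{-\tau}^*\,d\tau$, where $V_\tau$ is $O(e^{-\Re\lambda/2})$ in $\Psi^{-j}$. Moreover $D_kV_\tau$ is $O(2^{-k})$ in $\Psi^{1-j}$. For large $j$, both estimates for this part follow from Lemma~\ref{lem:quot}.

For the other part, write $A_k\Op(c)L_\tau B_k=e^{-\lambda\tau}V'_\tau\psi_{-\tau}^*$. By the change of variables formula, $V'_\tau$ is pseudodifferential. Modulo a uniformly smoothing operator, its symbol lies in $e^{G_k-G_k\circ\Psi_{-\tau}}S^0$ and is supported in $\operatorname{supp}c$. By Lemma~\ref{lem:esc}(iii), $V'_\tau$ is bounded in $\Psi^0$ uniformly in $k$. This gives the first estimate.

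Inserting $D_k$ with $k\ge1$ restricts the support to $2^{k-1}\le|\xi|\le2^{k+1}$, while $D_0$ is smoothing. By the second part of Lemma~\ref{lem:esc}(iii), the resulting operator is $O(2^{-k})$ in $\Psi^{-4n}$. The factor $f_i$ localizes it near $x_i$, where the two weights contribute $\kappa(x_i)^{-1/2}$. Lemma~\ref{lem:quot} now gives the second estimate. The proof for a fixed $f$ is the same.
\end{proof}

For $f\in C_c^\infty(M)$ define
\[
\Theta_f(s,\lambda)=\sum_{k\ge0}\tr\big(fD_k\Lambda R(s,\lambda)\big).
\]
Each $fD_k$ has a smooth compactly supported kernel. So each trace is the same on $\cH$ and on $\kappa^{1/4}\cH$, and it does not depend on the choice of an equivalent norm. We may therefore estimate the $k$-th term on $\kappa^{1/4}\cH_k$. Lemma~\ref{lem:trace} and Proposition~\ref{prop:cont} give
\begin{equation}\label{eq:sum}
\big|\tr\big(f_iD_k\Lambda R(s)\big)\big|\le C\,2^{-k}\kappa(x_i)^{-1/2},
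\end{equation}
locally uniformly in $|s|<b$ away from the poles. Likewise, for $0<s<b$, formula \eqref{eq:main} shows that the series for $\Theta_f$ converges uniformly for $\lambda\ge0$, and locally uniformly for complex $\lambda$ near $(0,\infty)$. Hence $\Theta_f(s,\cdot)$ is holomorphic near $(0,\infty)$ and continuous at $0$.

\begin{lemma}\label{lem:guil}
Let $\vartheta(\tau)=\int_0^\tau\varpi$. For $0\le f\in C_c^\infty(M)$, $0<s<b$ and $\lambda\ge0$,
\[
\Theta_f(s,\lambda)=\sum_\gamma\vartheta(\tau_\gamma)\frac{e^{-sT_\gamma-\lambda\tau_\gamma}\int_{\gamma^\sharp}f\,dt}{|\det(1-\mathcal P_\gamma)|}.
\]
\end{lemma}

\begin{proof}
We use Guillemin's trace formula \cite{Gu}; see also \cite[Appendix B]{DZ} and \cite[Section 4]{DG}. It states that for $a\in C_c^\infty((0,\infty))$,
\begin{equation}\label{eq:guil}
\tr^\flat\Big(f\int a(\tau)L_\tau\kappa^{-1}d\tau\Big)=\sum_\gamma a(\tau_\gamma)\frac{e^{-sT_\gamma-\lambda\tau_\gamma}\int_{\gamma^\sharp}f\kappa^{-1}d\tau}{|\det(1-\mathcal P_\gamma)|}.
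\end{equation}
Only a compact part of $M$ is involved here. The flat trace is the limit of the ordinary traces obtained by inserting the regularizers $D_0+\dots+D_k$.

For $j\ge1$ we have
\[
\Lambda R-\Lambda^{j+1}R=\int a_j(\tau)L_\tau\kappa^{-1}d\tau,\qquad a_j(\tau)=\int_0^\tau\big(\varpi-\varpi^{*(j+1)}\big).
\]
The functions $a_j\in C_c^\infty((0,\infty))$ are nonnegative and increase to $\vartheta$. By Lemma~\ref{lem:trace},
\[
\sum_k\big|\tr(fD_k\Lambda\cdot\Lambda^jR)\big|\le C_f\,(Ce^{-\lambda/2})^j .
\]
For large $\lambda$ this tends to $0$, so the formula follows from \eqref{eq:guil} and monotone convergence.

The right hand side of the formula is a Dirichlet series in $\lambda$ with nonnegative coefficients. By Landau's theorem, its sum is singular at its abscissa of convergence. Since $\Theta_f(s,\cdot)$ is holomorphic near $(0,\infty)$, the series converges and the formula holds for all $\lambda>0$. Monotone convergence gives the case $\lambda=0$.
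\end{proof}

\subsection{Continuation of the determinant}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We have $\vartheta(\tau_\gamma)=1$ for all but finitely many $\gamma$. Sum Lemma~\ref{lem:guil} over the $f_i$, with $\lambda=0$. By \eqref{eq:sum} and Definition~\ref{def:sharp}, the series $Z_1(s)$ converges for $\Re s>0$, and up to an entire function it equals
\begin{equation}\label{eq:Z}
\sum_{i,k}\tr\big(f_iD_k\Lambda R(s)\big).
\end{equation}
This double series converges locally uniformly in $|s|<b$ away from the resonances.

Let $s_0$ be a resonance and let $\sum_{l\ge1}\Pi_l(s-s_0)^{-l}$ be the polar part of $R(s)$ there. The difference
\[
R-\Lambda R=\int_0^2(1-\vartheta(\tau))L_\tau\kappa^{-1}d\tau
\]
is entire as an operator from $C_c^\infty$ to $\mathcal D'$. So $\Lambda R$ has the same polar part as $R$. Integrating \eqref{eq:Z} term by term on a small circle, we find that its coefficient of $(s-s_0)^{-l}$ is $\sum_{i,k}\tr(f_iD_k\Pi_l)$.

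The partial sums of the $D_k$ and of the $f_i$ are uniformly bounded on $\cH$ and converge to the identity on $C_c^\infty(M)$. Hence they converge strongly. As $\Pi_l$ has finite rank, the coefficient equals $\tr\Pi_l$. By Proposition~\ref{prop:cont}, this is the multiplicity of $s_0$ for $l=1$, and it vanishes for $l\ge2$.

Since $b$ is arbitrary, $Z_1$ is meromorphic on $\C$, with simple poles whose residues are the multiplicities. Finally $d'/d=Z_1$ on $\Re s>0$, and the theorem follows.
\end{proof}

\begin{corollary}\label{cor:rule}
If in addition $\mu(M)<\infty$ and almost every geodesic is complete, then \eqref{eq:sumrule} holds.
\end{corollary}

\begin{proof}
We may assume $f\ge0$. Let $\bar f$ be its mean. The proof above shows that $Z_f$ is meromorphic, with polar coefficients $\tr(f\Pi_l)$. By Proposition~\ref{prop:axis}, $Z_f(s)-\bar f/s$ is holomorphic near $\Re s\ge0$.

We conclude by the Wiener-Ikehara argument. The function $Z_f$ is the Laplace transform of a positive measure $\nu$. Let $\phi\ge0$ be a Schwartz function with compactly supported Fourier transform. Fourier inversion, monotone convergence and the Riemann-Lebesgue lemma give
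\[
\int\phi(t-T)\,d\nu(t)\longrightarrow\bar f\int\phi .
\]
So the translates of $\nu$ are locally bounded, and their only vague limit is $\bar f\,dt$. This is \eqref{eq:sumrule}.
\end{proof}

\section{Explicit verification for surfaces}\label{sec:ex}

\subsection{Complete surfaces}

\begin{proof}[Proof of Corollary~\ref{cor:surf}]
Take $\kappa=\sqrt{-K}$ and let $\tilde N$ be the universal cover. Then (A) holds, and $|\nabla^j\kappa|\le C_j\kappa^{1+j}$. So $\kappa$ varies by a bounded factor on each ball $B(x,\delta/\kappa(x))$, for a fixed small $\delta$. By the Cartan-Hadamard theorem these are normal balls in $\tilde N$, and on them $\kappa(x)^2g$ has uniformly bounded curvature with all derivatives. This gives (B).

There are finitely many ends, and each is a half-cylinder. Let $\gamma\in\Gamma$ be represented by its boundary loop. We choose a $\gamma$-invariant convex function $\rho$ on $\tilde N$. It is the distance to a point if $\gamma$ is trivial, the distance to the axis if $\gamma$ is hyperbolic, and the Busemann function of the fixed point if $\gamma$ is parabolic. Busemann functions are $C^2$ \cite{HI}. So in all cases $\rho$ descends to a $C^2$ convex function with $|d\rho|=1$ on the end, outside a compact set.

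The curvature $u=\tr\Hess\rho\ge0$ of the level curves solves $u'+u^2=\kappa^2$ along gradient lines. Integrating over the preceding segment of length $\delta/\kappa$ gives $u\ge c\kappa$. Any $C^2$ extension of $\rho$ to the compact part satisfies (C).
\end{proof}

\subsection{The Weil-Petersson metric}

For both moduli spaces, Teichm\"uller space is the upper half-plane $\{z=x+iy\}$. The mapping class group acts through a subgroup $\Gamma$ of finite index in $PSL(2,\mathbb Z)$, and the Teichm\"uller metric is a multiple of the hyperbolic metric. The Weil-Petersson metric $g=\phi(z)|dz|^2$ is smooth, $\Gamma$-invariant and negatively curved \cite{Wo}. It is enough to examine the cusp $y\to\infty$. We use two known results.

The first is the expansion of Masur, in the form given by Wolpert \cite[Section 3]{Wo}. In a plumbing coordinate $t$,
\[
g=\frac{\pi^3|dt|^2}{|t|^2(-\log|t|)^3}\Big(1+O\big((-\log|t|)^{-3/2}\big)\Big).
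\]
Since $t$ is a holomorphic coordinate at the cusp, there is $c_0>0$ with
\begin{equation}\label{eq:masur}
\phi=c_0y^{-3}(1+\epsilon),\qquad\epsilon=O(1/y).
\end{equation}

The second is McMullen's primitive for the K\"ahler form \cite[Theorem 1.5 and Section 2]{Mc}. Let $\sigma(z,w)$ be the projective structure on the surface $z$ given by the simultaneous uniformization of $z$ and $w$, where $w$ lies in the lower half-plane. Fix $w_0$ and write $\sigma(z,w)-\sigma(z,w_0)=B(z,w)\,dz$. The function $B$ is holomorphic. By Nehari's bound this covector has bounded Teichm\"uller norm, that is, $|B|\le C/y$. McMullen's theorem states that the K\"ahler form is $d(iB(z,\bar z)\,dz)$. So $\phi$ is a constant multiple of $\partial_wB(z,\bar z)$, and Cauchy's estimates give
\begin{equation}\label{eq:mcm}
|\partial^\alpha\phi|\le C_\alpha y^{-2-|\alpha|}.
\end{equation}
This way of bounding derivatives of the metric is taken from \cite{BMW}.

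\begin{proof}[Proof of Corollary~\ref{cor:WP}]
By \eqref{eq:masur} and \eqref{eq:mcm}, for large $y$ we have $|\epsilon|\le C/y$ and $|y^{|\alpha|}\partial^\alpha\epsilon|\le C_\alpha y$ for all $\alpha$. Interpolating between $C^0$ and $C^j$ on discs of radius $y/2$, with $j$ large, gives
\[
|y^{|\alpha|}\partial^\alpha\epsilon|\le C_\alpha y^{-1/2}\qquad\text{for all }\alpha .
\]
Consequently
\[
K=-\frac{(\partial_x^2+\partial_y^2)\log\phi}{2\phi}=-\frac{3y}{2c_0}\big(1+O(y^{-1/2})\big),
\]
and the remainder obeys the same derivative bounds. Take $\kappa=\sqrt{-K}\asymp y^{1/2}$. Then $\kappa^2g$ is the hyperbolic metric times a function whose logarithm is bounded with all hyperbolic derivatives. This proves (A) and (B).

In the cusp, let $\rho=2\sqrt{c_0}\,y^{-1/2}$. The model metric $g_0=c_0y^{-3}|dz|^2$ equals $d\rho^2+\mathrm{const}\cdot\rho^6dx^2$, and its Hessian of $\rho$ is $\frac3\rho(g_0-d\rho^2)$. The Christoffel symbols of $g$ and $g_0$ differ by $O(y^{-3/2})$, and $\partial\rho=O(y^{-3/2})$. So the two Hessians differ by $O(y^{-3})|dz|^2$. In other words,
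\[
\Hess\rho=\frac3\rho(g_0-d\rho^2)+O(1)
\]
in the norm of $g$. Since $1/\rho\asymp\kappa$, this proves (C).

The same formula shows that $\rho$ has no local maximum along a geodesic deep in the cusp. Hence all closed geodesics meet a fixed compact set. The region $e^j\le y\le e^{j+1}$ of the quotient is covered by boundedly many unit balls for $\hat g$, and $\kappa\asymp e^{j/2}$ there. So the ends are sharp.

Finally, $\int\kappa\,d\mu<\infty$ by \eqref{eq:masur}, and $\psi_\tau$ preserves $\kappa\mu$. So almost every orbit is recurrent, and hence complete in the time $t$. Theorems~\ref{thm:res} and~\ref{thm:det} and Corollary~\ref{cor:rule} therefore apply.
\end{proof}

\appendix

\section{Quantization on quotients of manifolds with bounded geometry}\label{app}

The injectivity radius of $M$ may tend to zero. We therefore quantize on $S\tilde N$, where the uniform calculus of \cite{Sh} is available, and then pass to the quotient.

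Let $S^j$ be the class of $\Gamma$-invariant symbols which satisfy, uniformly in the charts and in $h$,
\[
|\partial_z^\alpha\partial_\xi^{\alpha'}a|\le C_{\alpha\alpha'}\langle\xi\rangle^{j+|\alpha|/4-3|\alpha'|/4}.
\]
For $\delta$ less than half the injectivity radius of $S\tilde N$, set
\[
\Op(a)u(z)=\frac1{(2\pi h)^{2n-1}}\int_{T_z^*}\int_{T_z}e^{-i\xi(v)/h}a(z,\xi)\,\chi(|v|/\delta)\,u(\exp_zv)\,dv\,d\xi .
\]
Let $\Psi^j$ be the class of $\Gamma$-equivariant operators which are pseudodifferential of this type, uniformly in the charts, and whose kernels are supported within bounded distance of the diagonal. These operators act on invariant distributions.

Products, adjoints, elliptic parametrices, and conjugation by $\kappa^a$ or by $\psi_\tau^*$ for bounded $\tau$ are all computed in charts. So the usual asymptotic expansions hold, in powers of $h\langle\xi\rangle^{-1/2}$, with bounds depending on finitely many seminorms. The same is true with the weights $e^{\pm G_k}$: one estimates each term of the expansion with its weight, and expands far enough to make the remainder of arbitrarily low order (compare the appendix of \cite{FRS}). The space $H^j$ is the completion of $C_c^\infty(M)$ for the Sobolev norm defined by this calculus and by the measure $\mu$.

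Two estimates need an argument on the quotient.

\begin{lemma}\label{lem:quot}
Every $V\in\Psi^0$ is bounded on $L^2(M)$, uniformly in $h$. Let $h$ be fixed, and suppose that $V\in\Psi^{-4n}$ has its range supported in a ball of radius $C$ in $M$. Then $V$ is of trace class on $L^2(M)$. Both norms are bounded by finitely many seminorms of $V$, independently of the ball.
\end{lemma}

\begin{proof}
On the cover, the local theory gives
\[
\|Vu\|^2_{L^2(B(z,1))}\le C\|u\|^2_{L^2(B(z,C))}
\]
for all $z$. Take $u$ invariant, and integrate in $z$ over a fundamental domain with respect to the Riemannian volume. Both sides become comparable to squared norms in $L^2(M)$, which proves the first claim.

For the second, let $\mathcal B\subset M$ be a ball of bounded radius, and let $z$ be a lift of its centre. On $\mathcal B$ the measure $\mu$ is comparable to a constant multiple of the Riemannian volume, so we may use the latter. Let $n_z$ be the number of $\gamma\in\Gamma$ with $d(z,\gamma z)\le C'$, for a large fixed $C'$. A ball of bounded radius around $z$ covers each point of $\mathcal B$ at least $n_z$ times, so $\operatorname{vol}(\mathcal B)\le C/n_z$.

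An element of $\Psi^{-2n}$ has a bounded kernel on the cover. Its kernel on $\mathcal B\times\mathcal B$ is therefore $O(n_z)$, and its Hilbert-Schmidt norm there is $O(n_z\operatorname{vol}(\mathcal B))=O(1)$. By the parametrix construction, write $1=V_1V_2+V_3$ with $V_1\in\Psi^{2n}$ and $V_2,V_3\in\Psi^{-2n}$. Then
\[
V=(VV_1)V_2+VV_3 .
\]
All four factors have order at most $-2n$, and they may be restricted to a slightly larger ball without changing the products. So $V$ is a sum of two products of Hilbert-Schmidt operators with uniformly bounded norms.
\end{proof}

\end{document}
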